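\documentclass[pra,onecolumn,aps]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{Escape and Capture of Dark Solitons in Weak Potential Barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations suggest that a dark soliton speeds up when it emits sound, and therefore cannot be held between two barriers. We prove this for the one-dimensional Gross-Pitaevskii equation with a generic weak localized potential, $\delta$ barriers included. Every solution that starts near a black or gray soliton in the energy space either escapes and converges locally to a free dark soliton, or converges locally to a pinned black soliton. Slow solitons obey a Larmor law with a sharp constant, uniformly for all times. It follows that an incident soliton is never captured between the barriers, and that one which clears the first of two equal barriers also clears the second. We compute the radiative shift of the critical speed and show that unequal barriers act as a diode. Finally, we show that escape can fail: for some incident speed the soliton comes to rest on top of a barrier.
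\end{abstract}

\maketitle

\section{Introduction}

A dark soliton that meets an impurity in a Bose-Einstein condensate moves, to a first approximation, like a particle in an effective potential~\cite{fr,bp}. It also emits sound, with a power that asymptotic and numerical studies find to be proportional to its squared acceleration~\cite{pka,parker}. Since the energy of a dark soliton decreases with its speed, this loss acts as an anti-damping~\cite{ba}.

Tsitoura, Anastassi, Marzuola, Kevrekidis and Frantzeskakis~\cite{src} examined the consequences for a pair of barriers, a setting in which bright solitons show trapping and a diode effect~\cite{al}. In their simulations, a dark soliton that passed one barrier also passed an equal second one. A soliton enclosed by raising a barrier behind it left after finitely many oscillations. They concluded that dark solitons always escape, and conjectured that, for very general potentials, an incident soliton converges to a dark soliton moving to the left or to the right. Their particle model is conservative, so these conclusions rest on the simulations. They posed the inclusion of the radiation as an open problem.

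Without a potential, dark solitons are known to be asymptotically stable~\cite{bgs,gs}. Recent work gives direct virial estimates for gray solitons~\cite{hm1}, and modified scattering for suitably prepared data~\cite{hz}. With a weak potential, Pelinovsky and Kevrekidis~\cite{pk} constructed pinned black solitons and proved that they are generically spectrally unstable. They also conjectured a Newton equation with gain on a long finite time interval. Stationary states at a $\delta$ impurity were analyzed in Ref.~\cite{ilr}, and Holmer and Malik~\cite{hm2} justified effective dynamics over finite times for gray solitons in a slowly varying momentum field. To our knowledge, no earlier result determines the fate of a dark soliton scattered by a potential.

Our aim here is to do so for generic weak potentials. We prove asymptotic stability in the energy space, with exactly two outcomes, escape and capture (Theorem~\ref{t1}). We then prove the acceleration-squared law for all times (Theorem~\ref{t2}). These results give the no-trapping statements of Ref.~\cite{src}, a sharp order for the lifetime, and the radiative correction to the critical speed (Theorems~\ref{t3}--\ref{t5}). They also show that the conjecture of Ref.~\cite{src} needs an exception, namely capture on top of a barrier.

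We use the change of variables by which Holmer and Zhang~\cite{hz} remove the soliton from the unforced equation; they trace its algebra to classical work on the Kaup system~\cite{kaup}. Pairing a virial functional with a linear one to detect radiation damping follows Kowalczyk, Martel and Mu\~noz~\cite{kmm}. The conclusion resembles the relaxation theorem for a particle coupled to a wave field~\cite{ksk}. The new steps are a virial estimate that survives the forcing, including at turning points where the soliton is black, and a completion of squares that yields the exact radiated power.

The paper is organized as follows. Section II presents the model and the two general theorems. Section III applies them to barriers, and Section IV lists what remains open. The general theorems are proved in the Appendices.

\section{Theoretical Analysis: Particle and Sound Dynamics}

We consider the Gross-Pitaevskii equation with unit chemical potential,
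\begin{equation}
iu_t=-\tfrac12u_{xx}+(|u|^2-1)u+Vu,\qquad V=\ep V_0,\quad 0<\ep\ll1 .
\label{gp}
\end{equation}
Here $V_0$ is a real measure with $\int e^{3|x|}\,d|V_0|<\infty$, for instance a sum of Gaussians and $\delta$ functions. For $V=0$ the dark solitons are $Q_c(x-ct)$, where
\[
Q_c(x)=\sqrt{1-c^2}\,\tanh\big(\sqrt{1-c^2}\,x\big)+ic,\qquad |c|<1 .
\]
The effective potential is~\cite{bp,pk}
\begin{equation}
W=\ep W_0,\qquad W_0(a)=\tfrac14\int\sech^2(x-a)\,V_0(dx).
\end{equation}
Throughout the paper we assume:
\begin{center}
(H)\quad every critical point of $W_0$ is nondegenerate, and $\int e^{\pm2x}V_0(dx)\neq0$.
\end{center}
The second condition is automatic for barriers. It gives $|W_0'(a)|\asymp e^{-2|a|}$ at infinity, so there are finitely many critical points $x_1<x_2<\cdots$. For one Gaussian or $\delta$ barrier, $W_0$ has a single critical point, which is nondegenerate, and strictly convex tails. Hence (H) holds for any sufficiently separated pair of such barriers. In general, Sard's theorem shows that (H) can be achieved by adding arbitrarily small $\delta$ functions to $V_0$.

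Let $b=1+O(\ep)$ be the positive stationary background. Appendix A constructs it, together with a force $f_*$ such that
\begin{equation}
|f_*+W'|+|f_*'+W''|\lesssim\ep^2e^{-2|a|}.
\label{fstar}
\end{equation}
By (H), the zeros of $f_*$ are points $a_j=x_j+O(\ep)$, and
\begin{equation}
|f_*(a)|\asymp\ep\,d(a)\,e^{-2|a|},\qquad d(a)=\min\{1,\min_j|a-a_j|\}.
\label{fsize}
\end{equation}
Each $a_j$ carries a real stationary solution $U_j=\tanh(x-a_j)+O(\ep)$. These are the pinned black solitons of Ref.~\cite{pk}.

We describe a soliton on the background by applying the coordinates of Ref.~\cite{hz} to $u/b$:
\begin{equation}
u=b\,e^{i\theta}(r+is),\qquad s=\la-\tfrac12v,\qquad v=\theta_x,\qquad \int r\sech^2(x-a)\,dx=0 .
\label{rep}
\end{equation}
The functions $\theta$ and $r$ are real. The numbers $\la$ and $a$ are the \emph{velocity} and the \emph{center}. With $\kappa=\sqrt{1-\la^2}$, the \emph{size} of the perturbation is
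\[
\mu=\|r-\kappa\tanh\kappa(\cdot-a)\|_{H^1}+\|v\|_{H^1}.
\]
The state $bQ_c(\cdot-x_0)$ has $(\la,a,\mu)=(c,x_0,0)$. By Lemma~\ref{coord} below, every nearby state in the energy space has a representation (\ref{rep}) with small $\mu$. No localization of the perturbation is required.

\begin{theorem}[Escape or capture]\label{t1}
Let $0<c_0<1$. There are $\delta_0,C>0$, depending only on $V_0$ and $c_0$, with the following property. Suppose that $\sqrt\ep\le\delta\le\delta_0$, $\mu(0)\le\delta$ and $|\la(0)|\le c_0$, with $a(0)$ arbitrary. Then Eq.~(\ref{rep}) holds for all $t\ge0$, with $\la,a\in C^1$ and
\begin{equation}
\sup_{t\ge0}\big(\mu^2+|\la^2-\la(0)^2|\big)+\int_0^\infty\big[\dot\la^2+(\dot a-\la)^2\big]dt\le C\delta^2 .
\label{stab}
\end{equation}
Both $\la(t)$ and $a(t)/t$ converge to a limit $c_\infty$. With $\vartheta(t)=\theta(a(t),t)$, exactly one of the following holds as $t\to\infty$, locally uniformly in $x$.
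\begin{itemize}
\item Escape: $a\to+\infty$ or $a\to-\infty$, and $e^{-i\vartheta}u(a+x,t)\to Q_{c_\infty}(x)$.
\item Capture: $c_\infty=0$, $a\to a_j$ for some $j$, and $e^{-i\vartheta}u(x,t)\to U_j(x)$.
\end{itemize}
The conditions $c_\infty>0$ and $c_\infty<0$ are open in the initial data.
\end{theorem}

The barriers matter most for speeds of order $\sqrt\ep$. Fix $C_0$, and call a solution \emph{slow} if $\la(0)^2\le C_0\ep$ and $\mu(0)^2\le\ep$. Define
\[
H(t)=\tfrac12\la^2+W(a),\qquad N(t)=\int_0^t\dot\la^2\,dt' .
\]

\begin{theorem}[Larmor law]\label{t2}
For every $\eta>0$ there is $C_\eta$ such that, for all sufficiently small $\ep$, every slow solution satisfies
\begin{equation}
\big|H(t)-H(0)-\tfrac12N(t)\big|\le\eta N(t)+C_\eta\big(\mu(0)^2+\ep^2\big)\qquad\text{for all }t\ge0 .
\label{larmor}
\end{equation}
Moreover, $\mu(t)^2\lesssim N(t)+\mu(0)^2+\ep^2$.
\end{theorem}

One collision with a barrier contributes an amount of order $\ep^{3/2}$ to $N$. Thus, for exact soliton data, Eq.~(\ref{larmor}) resolves a single collision, and it remains valid after any number of them.

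The proofs also provide a local norm $\zeta(t)$ of the sound such that, for slow solutions,
\begin{equation}
|\dot\la-f_*(a)|\lesssim\ep e^{-|a|}(\zeta+\la^2),\qquad
\sup_t(\zeta^2+\la^2)+\int_0^\infty\big(\zeta^2+\ep\la^2e^{-|a|}\big)dt\lesssim\ep .
\label{slow}
\end{equation}

\section{Scattering Results}

We use the scaled variables
\[
\tau=\sqrt\ep\,t,\qquad p=\la/\sqrt\ep,\qquad \cE=\tfrac12p^2+W_0(a),\qquad \cN=\ep^{-3/2}N=\int_0^\tau p_\tau^2\,d\tau' .
\]
We take $C_0$ so large that, by Eq.~(\ref{stab}) with $\delta=\sqrt\ep$, the condition $\la(0)^2>C_0\ep$ implies $\la^2\ge\ep$ at all times. Such solitons escape in their initial direction.

\subsection{Absence of trapping}

\begin{theorem}\label{t3}
For every $\ell>0$ there is $\delta_1>0$ such that the following holds for small $\ep$. Suppose that $\mu(0)\le\delta_1\sqrt\ep$ and $|\la(0)|\le c_0$. Suppose also that $(a,p)$ starts at distance at least $\ell$ from $(x_j,0)$, for each local minimum $x_j$ of $W_0$. Then the soliton either escapes or is captured at a local maximum. The total time $t$ that it spends in any fixed compact interval free of local maxima is $O(1/\ep)$.
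\end{theorem}

\begin{proof}
If the solution is not slow, it escapes, and the time bound follows from Eq.~(\ref{Theta}). If it is slow, then $N\lesssim\ep$, and Eq.~(\ref{larmor}) gives
\begin{equation}
\cE(t_2)\ge\cE(t_1)-C\eta-2C_\eta(\delta_1^2+\ep)\qquad(t_1<t_2).
\label{mono}
\end{equation}
The loss can be made as small as we wish by choosing first $\eta$, and then $\delta_1$ and $\ep$. We may assume that $\ell$ is small. On the circle of radius $\ell$ about a minimum $(x_j,0)$ we then have $\cE-W_0(x_j)\gtrsim\ell^2$. An orbit that crosses this circle keeps such a lower bound, so it stays a fixed distance from $(x_j,0)$. Theorem~\ref{t1} now gives the first claim.

On a compact interval free of maxima it follows that $p^2+d(a)^2\gtrsim1$. By Eqs.~(\ref{fsize}), (\ref{stab}) and (\ref{slow}),
\[
\int_0^\infty\big(p^2e^{-|a|}+d(a)^2e^{-4|a|}\big)dt\lesssim1/\ep ,
\]
which gives the second claim.
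\end{proof}

The order $1/\ep$ is sharp. Indeed $N(t)\lesssim\ep^2t$, so by Eq.~(\ref{larmor}) an exact soliton placed in a well, with $\cE$ a fixed amount below both adjacent maxima, needs a time $\gtrsim1/\ep$ to leave.

\subsection{Symmetric potentials}

From now on $V_0\ge0$, and $W_m=\max W_0$. An \emph{incident soliton} is the solution with
\[
u(x,0)=b(x)\,Q_c(x-x_0),\qquad 0<c\le c_0,\qquad x_0\le x_1-1 .
\]
It is \emph{transmitted} if $c_\infty>0$ and \emph{reflected} if $c_\infty<0$. Below, $o(1)$ refers to $\ep\to0$, uniformly in time and in $x_0$. For a slow incident soliton, Theorem~\ref{t2} reads
\begin{equation}
\cE=\cE(0)+\sqrt\ep\,\big[\tfrac12\cN+o(1)(1+\cN)\big].
\label{lar2}
\end{equation}
By Eqs.~(\ref{fstar}), (\ref{stab}) and (\ref{slow}), $a_\tau-p$ is $o(1)$ in $L^2(d\tau)$, and $p_\tau+W_0'(a)$ is $o(1)$ in $L^\infty$. The Gronwall and Cauchy-Schwarz inequalities give two consequences.
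\begin{itemize}
\item[(a)] On $\tau$ intervals of bounded length, $(a,p)$ stays within $o(1)$ of a Newtonian orbit, and $\cN$ grows by $\int W_0'(a)^2d\tau+o(1)$.
\item[(b)] If $\pm p\ge p_0$ on $[\tau,\tau']$, with $p_0>0$ fixed, then $\pm[a(\tau')-a(\tau)]\ge\frac12p_0(\tau'-\tau)-o(1)$.
\end{itemize}
We also need to know that little is radiated during a long stay near a maximum or far from the barriers.

\begin{lemma}\label{wait}
Let $\mathcal I$ be a fixed closed interval, possibly unbounded, that contains no local minimum of $W_0$. During any one stay of a slow soliton in $\mathcal I$, the quantity $\cN$ grows by at most $C\sup_{\mathcal I}|W_0'|+o(1)$, with $C$ independent of $\mathcal I$.
\end{lemma}

\begin{proof}
Let $\Sigma=\sup_{\mathcal I}|f_*|$. If $\mathcal I$ contains a maximum $x_j$, let $\Phi(a)$ be $\|f_*'\|_\infty(a-a_j)$, truncated at $\pm\Sigma$. Otherwise let $\Phi=\Sigma\sgn f_*$. On $\mathcal I$ we have
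\[
f_*\Phi\ge f_*^2,\qquad 0\le\Phi'\lesssim\ep,\qquad e^{-2|a|}|\Phi|\le C_{\mathcal I}|f_*| .
\]
Since $\la\dot a\ge-\frac14(\dot a-\la)^2$, Eq.~(\ref{slow}) gives
\[
\frac{d}{dt}(\la\Phi)\ge\tfrac12f_*\Phi-C_{\mathcal I}\big[\ep^2\zeta^2+\ep^2\la^2e^{-|a|}+\ep(\dot a-\la)^2\big].
\]
The bracket has time integral $O(\ep^2)$, and so does $(\dot\la-f_*)^2$. Hence $\int\dot\la^2dt\le C\sqrt\ep\,\Sigma+C_{\mathcal I}\ep^2$ over the stay.
\end{proof}

\begin{theorem}\label{t4}
Suppose that $W_0(x_1)=W_m$, as for two equal barriers, and fix $\ell>0$. For small $\ep$, every incident soliton whose center reaches $x_1+\ell$ is transmitted.
\end{theorem}

\begin{proof}
We may assume that the soliton is slow and that $\ell$ is small. Let $\tau_1$ and $\tau_2$ be the first arrival times at $x_1$ and $x_1+\ell$. Then $\cE(\tau_1)\ge W_m$, and $\cN(\tau_1)\lesssim1$ by Lemma~\ref{wait}. By Eq.~(\ref{lar2}), $\cE\ge W_m-o(1)$ after $\tau_1$.

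Consider the last crossing of $[x_1+\ell/2,x_1+\ell]$ before $\tau_2$. During it $|p|\gtrsim\ell$, and (b) forces $p>0$. Since $p$ is bounded, the crossing lasts a time $\gtrsim\ell$, during which $|p_\tau|\gtrsim\ell$. Thus $\cN(\tau_2)-\cN(\tau_1)\gtrsim\ell^3$. Equation~(\ref{lar2}) now gives $\cE-W_m\gtrsim\ell^3\sqrt\ep$ for all $\tau\ge\tau_2$, so $p$ stays above a positive constant.
\end{proof}

\subsection{Asymmetric potentials}

For general $V_0\ge0$, let $x_*$ be the leftmost point at which $W_0=W_m$. Define $\Gamma$ and the energy offset $\alpha$ by
\begin{equation}
\Gamma=\frac12\int_{x_0}^{x_*}\frac{W_0'(x)^2\,dx}{\sqrt{2(W_m-W_0(x))}},\qquad
\tfrac12c^2+W(x_0)=\ep W_m+\ep^{3/2}\alpha .
\label{Gamma}
\end{equation}
The integrand is $O(|W_0'|)$, because $W_0'^2\le2\|W_0''\|_\infty(W_m-W_0)$. The conservative particle model puts the threshold at $\alpha=0$. The true threshold is $\alpha=-\Gamma$.

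\begin{theorem}\label{t5}
Fix a small $\eta>0$. For small $\ep$, uniformly in $x_0$, the following hold.
\begin{itemize}
\item[(i)] If $\alpha\ge-\Gamma+\eta$, the incident soliton is transmitted.
\item[(ii)] If $-1/\eta\le\alpha\le-\Gamma-\eta$, it is reflected.
\item[(iii)] For at least one speed with $|\alpha+\Gamma|<\eta$, it is captured at a global maximum of $W_0$.
\end{itemize}
\end{theorem}

\begin{proof}
Only slow solitons need to be considered. If $\alpha\ge1$, Eq.~(\ref{lar2}) keeps $p^2\ge\sqrt\ep$, which gives transmission. So let $\alpha$ be bounded, and fix $\ell\ll\eta$.

While $\cN$ is bounded we have $\cE=W_m+o(1)$, so $|p|$ is bounded below away from the global maxima. If $x_0<-1/\ell$, Lemma~\ref{wait} and (b) show that the soliton reaches $-1/\ell$ with $\cN=O(\ell)$. By (a), it then follows the separatrix $p=\sqrt{2(W_m-W_0)}$ to the point $x_*-\ell$. It arrives there with $p>0$ and
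\begin{equation}
\tfrac12\cN=\Gamma+O(\ell)+o(1).
\label{arrive}
\end{equation}

In case (i), since $\cN$ is nondecreasing, Eq.~(\ref{lar2}) gives $\cE\ge W_m+\frac12\eta\sqrt\ep$ at all later times. Hence $c_\infty>0$.

In case (ii), Lemma~\ref{wait} shows that Eq.~(\ref{arrive}) persists while $|a-x_*|\le2\ell$. During this stay $\cE\le W_m-\frac12\eta\sqrt\ep$, so the center cannot reach $x_*$. Nor can it be captured there, since that would give $\cE\to W_m-O(\ep^2)$. By Theorem~\ref{t1}, it leaves through $x_*-2\ell$, and by (b) it does so with $p<0$. By (a), it reaches $-2/\ell$ with $\cN$ bounded. Lemma~\ref{wait} and (b) then keep it in $a\le-1/\ell$, with $p$ below a negative constant.

Finally, for $|\alpha+\Gamma|\le\eta$ we have $\cE\ge W_m-o(1)$ at all times. Escape therefore implies $c_\infty\neq0$, and capture is possible only at a global maximum. The transmitted and the reflected speeds form disjoint open subsets of this interval of speeds, and each contains an endpoint. They cannot cover the interval, which proves (iii).
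\end{proof}

Part (iii) holds however far from the barriers the soliton starts. Thus the conjecture of Ref.~\cite{src} is correct for these potentials as regards asymptotic stability, but the limiting soliton need not move.

For $V=\ep\delta(x)$ and $x_0\to-\infty$, one has $W_0=\frac14\sech^2x$ and $\Gamma=\sqrt2/32$. The transition therefore occurs at
\begin{equation}
c=\sqrt{\ep/2}-\ep/16+o(\ep).
\end{equation}
The first term is the particle prediction, and the second is due to the sound.

Now take two unequal Gaussian or $\delta$ barriers, with the lower one on the left, and let $W_1$ be its contribution to $W_0$. Let $\Gamma_L$ and $\Gamma_R$ be the values of $\Gamma$ for incidence from far on the left and far on the right. As the separation of the barriers grows, dominated convergence gives
\[
\Gamma_L-\Gamma_R\longrightarrow\frac12\int_{-\infty}^{\infty}\frac{W_1'^2\,dx}{\sqrt{2(W_m-W_1)}}>0 .
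\]
Well-separated unequal barriers thus have a window of speeds, of width of order $\ep$, in which a soliton is transmitted from the left and reflected from the right. This diode has the opposite polarity to the one for bright solitons~\cite{al}.

\subsection{Time-dependent impurities}

Suppose that a slow incident soliton has passed the first barrier. At a time $t_*=o(1/\ep)$, let the potential be switched instantly to another one satisfying (H), for instance by raising that barrier. Then $N(t_*)=o(\ep)$, so $\mu(t_*)=o(\sqrt\ep)$ by Theorem~\ref{t2}. The switch changes $u/b$ by $O(\ep)$ in $H^1$. By Lemma~\ref{coord}, the new size is still $o(\sqrt\ep)$, and $(a,p)$ changes by $o(1)$.

Theorem~\ref{t3} therefore applies, unless the switch leaves the soliton almost at rest at the bottom of a well. The soliton escapes or settles on a maximum, and it spends a time $O(1/\ep)$ inside the well.

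The second outcome cannot be excluded for solitons that start inside a well. Let $V_0\ge0$ be even, with a minimum of $W_0$ at the origin. Consider the data $bQ_c(\cdot-x_0)$ with $(x_0,c/\sqrt\ep)$ on a small circle about the origin. An escaping soliton passes a global maximum, so $c_\infty\ne0$ by Eq.~(\ref{mono}). The sets of data escaping to the left and to the right are then open and disjoint, and the symmetry $u(x)\mapsto-u(-x)$ exchanges them. They cannot cover the circle.

\section{Conclusions and Future Challenges}

For weak potentials satisfying (H), we have determined the long-time behavior of every solution that starts near a dark soliton. The Larmor law holds for all times. It prevents trapping between barriers, lowers the critical speed, and produces a diode effect. The only alternative to escape for an incident soliton is capture on a maximum, and this does occur.

Several questions remain. We have not shown that the capture speed is unique, and we obtain no rate of convergence. Strong barriers, degenerate critical points and gradual switching are not covered. For strong barriers one would first have to understand the spectrum of the pinned solitons. Dark-bright solitons would require a vector version of the coordinates (\ref{rep}).

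\appendix

\section{Coordinates and equations of motion}

We write $\xi=x-a$, $S=\sech\xi$ and $T=\kappa\tanh\kappa\xi$.

\subsection{Background and pinned profiles}

The stationary equation is $(2-\frac12\partial_x^2)(b-1)=-Vb-3(b-1)^2-(b-1)^3$, with Green's function $\frac12e^{-2|x|}$. A contraction in $e^{-2|x|}L^\infty$ gives
\[
b=1+b_1+O(\ep^2e^{-2|x|}),\qquad b_1=-\tfrac12e^{-2|\cdot|}*V=O(\ep e^{-2|x|}),
\]
and the same bounds hold for first derivatives. Since $(2-\frac12\partial_x^2)S^2=3S^4$,
\begin{equation}
3\int b_1S^4\,dx=-4W(a).
\label{bW}
\end{equation}
Put $\beta=b'/b$ and $\nu=b^2-1$. Then $w=u/b$ and $n=1-|w|^2$ satisfy
\begin{equation}
iw_t+\tfrac12w_{xx}+nw=P[w]:=-\beta w_x-\nu nw,\qquad E=\tfrac12\int\big(b^2|w_x|^2+b^4n^2\big)dx=\text{const}.
\label{weq}
\end{equation}
The energy space $\{E<\infty\}$ carries the metric
\[
{\rm dist}(w,\tilde w)=\|w-\tilde w\|_\infty+\|w_x-\tilde w_x\|_2+\|n-\tilde n\|_2 .
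\]
The operator $-\frac12b^{-2}\partial_xb^2\partial_x$ is self-adjoint on $L^2(b^2dx)$, with domain $H^2$ and form domain $H^1$. The nonlinearity is locally Lipschitz on $w(0)+H^1$. The usual fixed point argument (cf.\ Refs.~\cite{ger,ilr}) therefore gives a global continuous flow that preserves the condition $w_x\in H^1$. We calculate with these regular solutions. The resulting bounds, and the equations for $\dot\la$ and $\dot a$, involve only energy norms and extend by approximation.

For each $a$ we seek $r_*=\tanh\xi+\rho$ and a number $\Lambda$ such that
\begin{equation}
\tfrac12r_*''+(1-r_*^2)r_*=P[r_*]+\Lambda S^2,\qquad\int\rho S^2dx=0 .
\label{LS}
\end{equation}
The linearization $\frac12\partial_x^2-2+3S^2$ has kernel spanned by $S^2$, and essential spectrum $(-\infty,-2]$. It is invertible on the complement of $S^2$, also with the weight $\cosh(\xi/2)$. Moreover $|P[\tanh\xi]|\lesssim\ep e^{-|a|-|\xi|}$. A contraction in the weighted $H^2$ space gives
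\begin{equation}
|\partial_a^j\rho|+|\partial_a^j\rho_x|\lesssim\ep e^{-|a|-|\xi|/2}\qquad(j=0,1).
\label{rho}
\end{equation}
Here $\partial_a$ is taken at fixed $x$, so $\beta$ is never differentiated. Pairing Eq.~(\ref{LS}) with $S^2$ and using Eq.~(\ref{bW}), we find
\[
\tfrac43\Lambda=\int S^4(b_1'+2b_1\tanh\xi)\,dx+O(\ep^2e^{-2|a|})=-2W'(a)+O(\ep^2e^{-2|a|}),
\]
and likewise for the $a$ derivative. Let $m_*$ be the probability density proportional to $\exp(-2\int_a^xr_*)$, and set $f_*=\Lambda\int S^2m_*\,dx$. The last integral is $\frac23+O(\ep)$ in $C^1$, so Eq.~(\ref{fstar}) follows. At the zeros $a_j$ of $f_*$, the function $U_j=br_*$ is stationary.

\subsection{Existence of the coordinates}

Assume that $|\la|\le c_1=(1+c_0)/2$. We set $\gamma=1$ when treating solutions with $|\la|\le1/3$ throughout, and $\gamma=\sqrt{1-c_1^2}$ otherwise. Let $Kk=e^{-3\gamma|\cdot|/2}*|k|$.

\begin{lemma}\label{ode}
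Let $\|r-T\|_\infty\le\gamma/10$ and $k\in L^2+L^\infty$. Let $m$ be the probability density proportional to $\exp(-2\int_a^xr)$. Then $m\lesssim e^{-3\gamma|\xi|/2}$, and:
\begin{itemize}
\item[(i)] The equation $(\frac12\partial_x-r)F=k$ has a bounded solution if and only if $\int km\,dx=0$. This solution is unique, and $|F|\lesssim Kk$.
\item[(ii)] If $(\partial_x+2r)y=k$ and $\int yS^2dx=0$, then $|y|\lesssim Kk$.
\end{itemize}
\end{lemma}

\begin{proof}
If $x$ lies between $a$ and $x'$, then $m(x')/m(x)\le4e^{-3\gamma|x-x'|/2}$. For (i), integrate $(mF)_x=2mk$ from $+\infty$ when $x>a$, and from $-\infty$ when $x<a$. For (ii), integrating $(y/m)_x=k/m$ from $a$ gives $y=y(a)\,m/m(a)+O(Kk)$. The constraint yields $|y(a)|\lesssim Kk(a)$, and $e^{-3\gamma|\xi|/2}Kk(a)\le Kk(x)$.
\end{proof}

Following Ref.~\cite{hz}, define
\begin{equation}
g=r_x-n=r_x+r^2-\kappa^2-\la v+\tfrac14v^2 .
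\label{gdef}
\end{equation}
Both $g$ and $v$ vanish when $w$ is an exact soliton.

\begin{lemma}\label{coord}
Suppose that $bw$ has a representation (\ref{rep}) of small size $\mu$, and that $\varrho={\rm dist}(w,\tilde w)$ is small. Then $b\tilde w$ has a locally unique representation, which depends continuously on $\tilde w$. Its size is $O(\mu+\varrho)$, and its velocity and center are within $O(\varrho)$ of $\la$ and $a$.
\end{lemma}

\begin{proof}
We must solve $\frac12\tilde\theta_x+{\rm Im}(e^{-i\tilde\theta}\tilde w)=\tilde\la$. The linearization in $(\theta,\la)$ is $(\theta_1,\la_1)\mapsto(\frac12\partial_x-r)\theta_1-\la_1$. By Lemma~\ref{ode}(i), it is an isomorphism from $W^{1,\infty}\times\mathbb R$ to $L^\infty$. The implicit function theorem gives $\tilde\theta$ and $\tilde\la$ within $O(\varrho)$ of $\theta$ and $\la$. It then gives $\tilde a$, because $\int T_xS^2dx>0$.

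Both $e^{-i\tilde\theta}\tilde w_x$ and $\tilde n$ are within $O(\mu+\varrho)$ of $T_x$ in $L^2$. Apply to $\tilde w$ the identity
\begin{equation}
e^{-i\theta}w_x=r_x-sv-i(\tfrac12\partial_x-r)v .
\label{wx}
\end{equation}
Its imaginary part and Lemma~\ref{ode}(i) bound $\tilde v$ in $H^1$. Its real part then bounds $\tilde g$ in $L^2$. Finally, Eq.~(\ref{gdef}) reads $(\partial_x+r+T)(r-T)=g+\la v-\frac14v^2$, so Lemma~\ref{ode}(ii) bounds $\tilde r-\tilde T$ in $H^1$. The same estimates for differences give continuity.
\end{proof}

For a regular solution, $w_t$ is continuous in $L^2$. Lemma~\ref{ode}(i), applied to difference quotients, then shows that $\la$ is $C^1$ and that $\theta_t$ is continuous in $L^\infty$.

\subsection{Evolution equations}

Write $P[w]=e^{i\theta}(P_1+iP_2)$, so that
\[
P_1=-\beta(r_x-sv)-\nu nr,\qquad P_2=-\beta(s_x+rv)-\nu ns .
\]
Set $f=\dot\la$ and $F=\theta_t+g+\frac12v^2$. After multiplication by $e^{-i\theta}$, the real and imaginary parts of Eq.~(\ref{weq}) are
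\begin{align}
(\tfrac12\partial_x-r)F&=f+P_1,\label{Feq}\\
r_t&=\big[\tfrac14v_x-(\la+\tfrac12v)r\big]_x+sF+P_2 .\label{req}
\end{align}
The definition of $F$ gives the equation for $v$, and hence $s_t=\frac12(g+\frac12v^2)_x-rF-P_1$. Insert this and Eq.~(\ref{req}) in $g_t=(\partial_x+2r)r_t+2ss_t$, and use $r_x+r^2=g+1-s^2$. The result is a forced Kaup system:
\begin{equation}
v_t+(g+\tfrac12v^2)_x=F_x,\qquad
g_t+\big[(1+g)v-\tfrac14v_{xx}\big]_x=(sF+P_2)_x+2rP_2-2sP_1 .
\label{kaup}
\end{equation}

We now subtract the static deformation of the soliton. Put
\[
\bar r=T+\rho,\qquad\bar g=\rho_x+2T\rho+\rho^2,\qquad y=r-\bar r,\qquad h=g-\bar g .
\]
Then $\int yS^2dx=0$ and
\begin{equation}
h=y_x+(2r-y)y-\la v+\tfrac14v^2 .
\label{hy}
\end{equation}
By Lemma~\ref{ode}(ii), $|y|\lesssim K(|h|+|v|)$. In particular $\mu+\ep\asymp\sqrt{\cR}+\ep$, where
\[
\cR=\tfrac12\int\big(h^2+v^2+\tfrac14v_x^2\big)dx
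\]
is the energy of the sound.

Let $L\ge100/\gamma$ and $\omega=\sech^2(\xi/L)+\sech^2(x/L)$. Define
\[
\zeta^2=\int\omega\,(h^2+v^2+v_x^2)\,dx,\qquad\|k\|_*^2=\int\frac{k^2}{\omega}\,dx,\qquad q=\ep|\la|e^{-\gamma|a|},
\]
and $Z=|h|+|v|+|v_x|+|y|+|y_x|$. \emph{Constants are independent of $L$ unless they are written $C_L$.} The operator $K$ is uniformly bounded on $L^2$ with any weight whose logarithmic derivative is at most $2/L$ in modulus. In each such norm, $Z$ and $KZ$ are therefore controlled by $(h,v,v_x)$.

We have $T-\tanh\xi=O(\la^2)$, $T_x-S^2=O(\la^2e^{-3\gamma|\xi|/2})$ and $n=T_x-2T\rho-\rho^2+O(Z)$. Also
\[
e^{-2|x|-3\gamma|\xi|/2}\le e^{-\gamma|a|-|x|}.
\]
It follows that $|P[r_*]|\lesssim\ep e^{-|a|-|x|}$ and
\begin{equation}
|P_1-P[r_*]|\lesssim\ep e^{-2|x|}Z+|\la|qe^{-|x|},\qquad|P_2|\lesssim\ep e^{-2|x|}Z+qe^{-|x|}.
\label{Pb}
\end{equation}
The left side of Eq.~(\ref{LS}) equals $(\frac12\partial_x-r_*)g_*$, where $g_*=r_*'+r_*^2-1=\bar g-2(T-\tanh\xi)\rho$. Subtracting Eq.~(\ref{LS}) from Eq.~(\ref{Feq}) gives
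\[
(\tfrac12\partial_x-r)(F-\bar g)=f-\Lambda S^2+k,\qquad
k=P_1-P[r_*]+O\big((\la^2+|y|)(|\rho|+|\rho_x|)\big).
\]
By Eqs.~(\ref{rho}) and (\ref{Pb}),
\[
\|k\|_*\lesssim\ep\zeta+q,\qquad\int|k|m\,dx\lesssim\ep e^{-\gamma|a|}(\zeta+\la^2).
\]
The solvability condition is $f=\Lambda\int S^2m\,dx-\int km\,dx$. Since $r-r_*=y+O(\la^2)$, we have $\|m-m_*\|_1\lesssim\zeta+\la^2$. Therefore
\begin{equation}
|f-f_*(a)|\lesssim\ep e^{-\gamma|a|}(\zeta+\la^2)\lesssim\ep\zeta+q,\qquad|f|\lesssim\ep e^{-\gamma|a|}.
\label{force}
\end{equation}

Let $\sigma=S^2/\int S^2m\,dx$. Then $F=\bar g+fA+B$, where $A$ and $B$ are the bounded solutions of
\[
(\tfrac12\partial_x-r)A=1-\sigma,\qquad(\tfrac12\partial_x-r)B=k-\sigma\int km\,dx .
\]
Differentiating the first equation gives
\begin{equation}
(\tfrac12\partial_x-r)A_x=r_xA-\sigma_x .
\label{Ax}
\end{equation}
Lemma~\ref{ode}(i) and the relation $rA=\frac12A_x-1+\sigma$ now yield
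\begin{equation}
|A|\lesssim1,\qquad|A_x|+|A+\kappa^{-1}\sgn\xi|\lesssim e^{-\gamma|\xi|/2}+KZ,\qquad\|B\|_*+\|B_x\|_*\lesssim\ep\zeta+q .
\label{AB}
\end{equation}
The jump of $A$ across the soliton is what makes an accelerating soliton radiate.

Next, differentiate the constraint in Eq.~(\ref{rep}) and use Eq.~(\ref{req}):
\[
(\dot a-\la)\int r_xS^2dx=\int(S^2)_x\big(\tfrac14v_x-\tfrac12vr\big)dx-\int S^2(sF+P_2)\,dx .
\]
For $r=\tanh\xi$, the first two integrals equal $\frac43$ and $\frac12\int vS^4dx$. The last integral is $O(\ep\zeta+q)$. With $\bar v=\frac34\int vS^4dx$, we obtain
\begin{equation}
\dot a-\la=\tfrac12\bar v+O\big((\la^2+\mu+\ep)\zeta+q\big),\qquad|\dot a-\la|\lesssim\zeta+q .
\label{adot}
\end{equation}

In terms of $h$, the system (\ref{kaup}) becomes
\begin{equation}
v_t+(h+\tfrac12v^2)_x=(fA+B)_x,\qquad
h_t+\big[(1+h)v-\tfrac14v_{xx}\big]_x=(fsA+G_1)_x+G_0,
\label{sys}
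\end{equation}
with $G_1=(s-v)\bar g+sB+P_2$ and $G_0=2rP_2-2sP_1-\bar g_t$. We have $|s|\le|\la|+|v|$, and $|\bar g_t|\lesssim\ep e^{-|a|-|\xi|/2}(|\dot a|+|\la f|)$. Hence Eqs.~(\ref{Pb}), (\ref{AB}) and (\ref{adot}) give
\begin{equation}
\|G_0\|_*+\|G_1\|_*\lesssim\ep\zeta+q .
\label{G}
\end{equation}

Finally, Eq.~(\ref{wx}) gives the identity
\[
|w_x|^2+n^2=g^2+(1+g)v^2+\tfrac14v_x^2+\big(2\kappa^2r-\tfrac23r^3-\tfrac12rv^2\big)_x .
\]
In the terms of $E$ that contain $b^2-1$ or $b^4-1$, we replace $|w_x|$ and $n$ by $S^2$, with an $L^2$ error $O(\la^2+\sqrt\cR+\ep)$. By Eq.~(\ref{bW}),
\begin{equation}
E=\tfrac43\kappa^3-4W(a)+\cR+O\big(\ep\la^2+\ep^2+\ep\sqrt\cR+\cR^{3/2}\big).
\label{energy}
\end{equation}

\section{Decay of the sound and proof of Theorem \ref{t1}}

\subsection{Virial estimate}

We use a weight with two centers, one at the soliton and one at the potential:
\[
\psi=\tanh(\xi/L),\qquad\phi=\psi+L^{-1}\tanh(x/L),\qquad D=\int\phi_x\,(h^2+v^2+v_x^2)\,dx .
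\]
Thus $D\le\zeta^2\le L^2D$. We write $\cO$ for any quantity that satisfies
\[
|\cO|\le CL^{-1/2}(D+f^2)+C_Lq^2
\]
once $\mu+\ep$ is small enough in terms of $L$.

Let $I=\int\phi hv\,dx$. From Eq.~(\ref{sys}),
\begin{align*}
\dot I={}&\int\phi_x\big(\tfrac12h^2+\tfrac12v^2+\tfrac38v_x^2+hv^2\big)dx+\tfrac14\int\phi_{xx}vv_x\,dx-\dot a\int\psi_xhv\,dx\\
&+f\int\phi\,[hA_x+v(sA)_x]\,dx+\int\big[\phi hB_x+\phi vG_0-(\phi v)_xG_1\big]dx .
\end{align*}
The last integral is $O(\zeta(\ep\zeta+q))$ by Eqs.~(\ref{AB}) and (\ref{G}). The term containing $A$ is not localized as it stands. However, Eqs.~(\ref{hy}) and (\ref{Ax}) give the exact identity
\begin{align}
hA_x+v(sA)_x&=(y_x+2ry-y^2)A_x-\tfrac14(v^2A)_x\nonumber\\
&=\big[yA_x-(y^2+\tfrac14v^2)A\big]_x-2y(\bar r_xA-\sigma_x).
\end{align}
We integrate by parts, and use $|\phi|\le(1+|\xi|)/L$, $\phi_x\le2/L$ and Eq.~(\ref{AB}):
\[
\Big|\int\phi\,[hA_x+v(sA)_x]\,dx\Big|\lesssim D+\frac1L\int(1+|\xi|)e^{-\gamma|\xi|/2}|y|\,dx\lesssim D+L^{-1/2}\sqrt D .
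\]
Since $|f|\lesssim\ep$ and $|\phi_{xx}|\le2\phi_x/L$, we conclude that
\begin{equation}
\dot I=\int\phi_x\big(\tfrac12h^2+\tfrac12v^2+\tfrac38v_x^2\big)dx-\la\int\psi_xhv\,dx+\cO .
\label{I}
\end{equation}
The quadratic form on the right is $\gtrsim D$, because $|\la|\le c_1<1$.

To control $f$, let $\chi_1=1-|\psi|$ and $J_1=f_*(a)\int\chi_1v\,dx$. By Eqs.~(\ref{AB}) and (\ref{sys}),
\begin{align*}
\frac{d}{dt}\int\chi_1v\,dx&=-\int\psi_x\sgn\xi\,\big(h+\tfrac12v^2-\dot av-fA-B\big)dx\\
&=-\frac{2f}{\kappa}-\int\psi_x\sgn\xi\,(h-\la v)\,dx+O\big(|f|/L+(\mu+\ep)\zeta+q\big).
\end{align*}
Both $f-f_*$ and $f_*'\dot a$ are $O(\ep\zeta+q)$, and $|\int\chi_1v\,dx|\le C_L\zeta$. Hence
\begin{equation}
\dot J_1=-\frac{2f^2}{\kappa}-f\int\psi_x\sgn\xi\,(h-\la v)\,dx+\cO .
\label{J1}
\end{equation}
The integral here is $O(\sqrt D)$. We subtract a small fixed multiple of Eq.~(\ref{J1}) from Eq.~(\ref{I}), take $L$ large, and integrate in time. Since $|I|\le(1+1/L)\cR$ and $|J_1|\le C_L\ep\sqrt\cR$, this gives
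\begin{equation}
\int_0^t(D+f^2)\,dt'\le C\cR(t)+C_L\Big(\cR(0)+\ep^2+\int_0^tq^2dt'\Big).
\label{pre}
\end{equation}

\subsection{The remaining source}

Suppose first that $|\la|\le2\la_1$, with $\la_1$ small, so that $\gamma=1$. Choose a smooth function $\Phi$ with $|\Phi|\lesssim d(a)$ and $|\Phi'|\lesssim e^{-|a|}$, as follows. In a fixed neighborhood of each $a_j$, let $\Phi=a-a_j$. For large $|a|$, let $\Phi'=e^{-|a|}$, $|\Phi|\ge1$ and $\Phi f_*>0$. On the remaining compact set we have $|f_*|\gtrsim\ep$. By Eq.~(\ref{fsize}), therefore,
\[
\Phi'\ge e^{-|a|}-C\ep^{-2}f_*^2,\qquad f_*\Phi\ge C^{-1}\ep\,d^2e^{-2|a|}-C\ep^{-1}f_*^2 .
\]
Now
\[
\frac{d}{dt}(\la\Phi)=\la^2\Phi'+f_*\Phi+\la\Phi'(\dot a-\la)+(f-f_*)\Phi .
\]
By Eqs.~(\ref{force}) and (\ref{adot}), the last two terms are bounded by $\frac14\la^2e^{-|a|}+C\ep^2d^2e^{-2|a|}+C\zeta^2$. Using Eq.~(\ref{force}) again to replace $f_*^2$ by $f^2$, we obtain
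\begin{equation}
\tfrac12\la^2e^{-|a|}\le\frac{d}{dt}(\la\Phi)+C(\la^2+\ep)\ep^{-2}f^2+C\zeta^2 .
\label{M}
\end{equation}
Since $q^2\le\ep^2\la^2e^{-|a|}$, it follows that
\[
\int_0^tq^2dt'\lesssim\ep^2+\int_0^t\big[(\la_1^2+\ep)f^2+\ep^2\zeta^2\big]dt' .
\]
If $\la_1$ and $\ep$ are small in terms of $L$, the last integral is absorbed in Eq.~(\ref{pre}). We fix $L$, and then $\la_1$, in this way.

Suppose next that $\la_1/2\le|\la|\le c_1$, with $L$ chosen for the corresponding $\gamma$. For small $\mu+\ep$, Eq.~(\ref{adot}) gives $|\dot a|\ge\la_1/4$. Then $\int q^2dt\lesssim\ep^2$ directly. In both cases,
\begin{equation}
\int_0^t(D+f^2+q^2)\,dt'\le C\cR(t)+C_L\big(\cR(0)+\ep^2\big).
\label{decay}
\end{equation}

\subsection{Stability and convergence}

With $L$ fixed, consider the maximal time interval on which $\mu^2+|\la^2-\la(0)^2|\le\delta^{3/2}$. Lemma~\ref{coord} continues the coordinates as long as this bound holds. For small $\delta$, one of the two cases above applies throughout, according to whether $|\la(0)|\le\la_1$ or not. Equations~(\ref{adot}) and (\ref{decay}) give $\int(\dot a-\la)^2dt\le C\delta^{3/2}\le\delta$.

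On any subinterval where $|\la|\ge\delta$, the sign of $\la$ is fixed. There, the quantity $\Theta=\int|\la|e^{-\gamma|a|}dt$ satisfies
\begin{equation}
\Theta\le\Big|\int\dot a\,e^{-\gamma|a|}dt\Big|+\int|\dot a-\la|\,e^{-\gamma|a|}dt\le\frac2\gamma+\sqrt\Theta,\qquad\text{so}\quad\Theta\lesssim1 .
\label{Theta}
\end{equation}
By Eq.~(\ref{force}), $\la^2$ changes by $O(\ep)$ on such a subinterval. Applying this before the first and after the last time at which $|\la|\le\delta$, if there are such times, gives $|\la^2-\la(0)^2|\le\delta^2+C\ep$. Conservation of the energy (\ref{energy}) then gives $\cR\lesssim\delta^2$. These bounds improve the assumed one, so they hold for all times. Together with Eq.~(\ref{decay}), this proves Eq.~(\ref{stab}). Taking $\delta=\sqrt\ep$ and using Eqs.~(\ref{force}) and (\ref{M}) also proves Eq.~(\ref{slow}).

For a test function $\chi$, the integrals $\int\chi(\xi)v\,dx$ and $\int\chi(\xi)y\,dx$ are square integrable in time. They are Lipschitz in time by Eqs.~(\ref{req}) and (\ref{sys}), so they tend to zero. Since $v$ and $y$ are bounded in $H^1$, both tend to zero locally uniformly in $\xi$.

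If $|\la(0)|>\la_1$, then $|a|$ grows linearly. So $f$ is integrable and $\la$ converges.

If $|\la(0)|\le\la_1$, then $f_*(a(t))$ is Lipschitz and square integrable, so it tends to zero. The limit set of $a(t)$ in $[-\infty,\infty]$ is connected and lies in the finite set $\{a_j\}\cup\{\pm\infty\}$. It is therefore a single point. Moreover, $|\frac{d}{dt}\la^3|\lesssim\ep\la^2e^{-|a|}$ is integrable by Eq.~(\ref{M}), so $\la$ converges.

In both cases $a/t\to c_\infty$, because $\dot a-\la\in L^2$. In particular, $c_\infty=0$ if $a$ is bounded. The two alternatives of Theorem~\ref{t1} now follow from Eqs.~(\ref{rep}) and (\ref{rho}).

It remains to prove openness. Suppose that $\la(t_0)>c>0$. As long as $\la\ge c/2$,
\[
a(t)\ge a(t_0)+\tfrac c2(t-t_0)-\sqrt{t-t_0}\ge a(t_0)-\tfrac1c+\tfrac c4(t-t_0).
\]
If $a(t_0)$ is large in terms of $c$, Eq.~(\ref{force}) then gives $\int_{t_0}|f|\,dt<c/2$, and so $c_\infty\ge c/2$. These conditions at time $t_0$ are open in the data, and every solution with $c_\infty>c$ eventually meets them. The case $c_\infty<0$ is symmetric. \qed

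\section{Proof of Theorem \ref{t2}}

Here $\la^2+\mu^2\lesssim\ep$. Hence Eq.~(\ref{decay}) holds for every large $L$, once $\ep$ is small in terms of $L$. Let
\[
H_*=\tfrac12\la^2+\int_a^\infty f_*(x)\,dx=H+O(\ep^2).
\]
By Eqs.~(\ref{force}) and (\ref{adot}),
\[
4\dot H_*=4\la(f-f_*)-4f_*(\dot a-\la)=-2f\bar v+\cO+O(q\la^2).
\]

To compare $\bar v$ with the far field, let $\chi_2=\psi-\tanh\xi$ and $J_2=f_*(a)\int\chi_2h\,dx$. Since $(1-\frac14\partial_x^2)S^2=\frac32S^4$, Eq.~(\ref{sys}) gives
\[
\Big|\frac{d}{dt}\int\chi_2h\,dx-\int\psi_xv\,dx+2\bar v\Big|\le CL^{-2}\sqrt D+C_L\big[\sqrt\ep\,(\zeta+|f|)+q\big].
\]
As for $J_1$, it follows that $\dot J_2=f\int\psi_xv\,dx-2f\bar v+\cO$. Since $\int\psi_x\,dx=2$,
\begin{equation}
\frac{d}{dt}(4H_*-J_2)=2f^2-f\int\psi_x(v+f)\,dx+\cO+O(q\la^2).
\label{HJ}
\end{equation}
Combining Eqs.~(\ref{I}), (\ref{J1}) and (\ref{HJ}) completes two squares:
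\begin{equation}
\frac{d}{dt}(I-J_1+J_2-4H_*)\ge\tfrac12\int\psi_x\big[(h+f\sgn\xi)^2+(v+f)^2\big]dx+\cO+O(q\la^2).
\label{squares}
\end{equation}
The squares vanish precisely for the outgoing wave $v=-f$, $h=-f\sgn\xi$.

Put $Y=L^{-1/2}\cR(t)+C_L(\mu(0)^2+\ep^2)$, with $C_L$ large. Both $q^2$ and $q\la^2$ are $O(\ep^{3/2}\la^2e^{-|a|})$. By Eqs.~(\ref{M}) and (\ref{decay}), the error terms in Eqs.~(\ref{HJ}) and (\ref{squares}) therefore have integrals $O(Y)$ over $[0,t]$. The values of $J_1$ and $J_2$ at both endpoints are also $O(Y)$. Conservation of the energy (\ref{energy}) and the bound $|I|\le(1+1/L)\cR$ give
\begin{equation}
4[H(t)-H(0)]=\cR(t)+O(Y),\qquad I(t)-I(0)\le\cR(t)+O(Y).
\label{bal}
\end{equation}
The two leading terms $\cR(t)$ cancel when Eq.~(\ref{squares}) is integrated, which leaves
\[
\int_0^t\!\!\int\psi_x(v+f)^2\,dx\,dt'\lesssim Y .
\]
Integrating Eq.~(\ref{HJ}) and applying the Cauchy-Schwarz inequality, we obtain
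\[
\big|4[H(t)-H(0)]-2N\big|\lesssim\sqrt{NY}+Y\lesssim L^{-1/4}\big(N+\cR(t)\big)+C_L\big(\mu(0)^2+\ep^2\big).
\]
For large $L$, this and Eq.~(\ref{bal}) imply $\cR(t)\le4N+C_L(\mu(0)^2+\ep^2)$, which is the stated bound on $\mu(t)$. Substituting it back and choosing $L$ large in terms of $\eta$ gives Eq.~(\ref{larmor}). \qed

\end{document}
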